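\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\st}[1]{\vskip 3mm\noindent{\bf\underline{#1}}\quad}
\newcommand{\eop}{\hfill$\Box$\vskip 3mm}
\numberwithin{equation}{section}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Complete K\"ahler Manifolds Positively Curved at Infinity}
\vskip 10mm {\large\bf Abstract}
\end{center}

We extend Huber's compactification theorem to K\"ahler surfaces: a complete K\"ahler surface whose holomorphic bisectional curvature is positive outside a compact set is quasi--projective if it is noncompact, and is then a proper modification of an affine surface. In every dimension, the same curvature condition forces the analytic Chern number $\int Ric^n$ to be finite and the complement of a hypersurface to be affine algebraic. Nothing is assumed about the size of the curvature, the volume growth or the topology.

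\section*{\S1. Introduction}
\setcounter{section}{1}\setcounter{equation}{0}

Two classical theorems relate the curvature of a complete noncompact Riemann surface to its complex structure. If the curvature is positive everywhere, the surface is $\C$. If it is positive only outside a compact set, then by Huber \cite{Hu} the surface is a compact Riemann surface with finitely many points removed.

The first theorem led to the uniformization conjectures of Greene--Wu and Yau. Following the compactification method of Siu--Yau \cite{SY} and Mok \cite{Mo}, Chen and Zhu obtained the following result.

\st{Theorem} (Chen--Zhu \cite{CZ}) A complete noncompact K\"ahler $n$--manifold with bounded positive sectional curvature and $\int Ric^n<\infty$ is quasi--projective. For $n=2$ it is biholomorphic to $\C^2$.
\vskip 3mm

Much more is now known when the curvature is positive everywhere. Liu \cite{L2} proved Yau's conjecture under maximal volume growth. Datar, Pingali and Seshadri uniformized all surfaces of positive sectional curvature \cite{DPS1}, and showed that $\int Ric^n$ is finite whenever the bisectional curvature is positive \cite{DPS2}. A recent preprint of OpenAI \cite{O} announces Yau's conjecture in full, by means of the K\"ahler--Ricci flow.

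Here we study the analogue of the second theorem. The closest earlier result that we know is the following.

\st{Theorem} (Greene--Wu \cite{GW}) A complete noncompact K\"ahler manifold with positive sectional curvature outside a compact set is a proper modification of a Stein space at finitely many points.
\vskip 3mm

This gives no algebraic structure. Its proof rests on convex exhaustion functions, which bisectional curvature does not provide. Our result is the following.

\st{Main Theorem} Let $M$ be a connected complete noncompact K\"ahler manifold of dimension $n\ge2$ whose holomorphic bisectional curvature is positive outside a compact set.

(i) The integral $\int_M Ric^n$ converges absolutely.

(ii) There are a holomorphic map $G:M\to\C^n$ and a nonzero polynomial $P$ such that
$$G:\{P\circ G\ne0\}\longrightarrow\{P\ne0\}$$
is a finite unramified covering. In particular, the complement of a hypersurface in $M$ is an affine algebraic variety, and $\pi_1(M)$ is finitely generated.

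(iii) If $n=2$, then $M$ is biholomorphic to $X\setminus D$, where $X$ is a smooth projective surface and $D$ is a connected curve. Moreover $M$ is a proper modification of a normal affine surface at finitely many points.
\vskip 3mm

So for $n=2$ the manifold is holomorphically convex and has finite topological type. Ramanujam \cite{R} proved that a smooth algebraic surface homeomorphic to $\R^4$ is $\C^2$. Hence:

\st{Corollary} A complete K\"ahler surface which is homeomorphic to $\R^4$ and has positive bisectional curvature outside a compact set is biholomorphic to $\C^2$.
\vskip 3mm

The topology of $M$ can be complicated. Let $\Gamma\subset U(n)$ be a finite group acting freely on the unit sphere. A complete $U(n)$--invariant metric of positive bisectional curvature on $\C^n$ (see \cite{WZ}) descends to $\C^n/\Gamma$. After a change on a compact set it becomes a K\"ahler metric on any projective resolution. Thus one cannot expect to identify $M$ with a single model.

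For $n\ge3$ we fall short of the full analogue of Huber's theorem. We do not prove that the algebraic structure in (ii) extends across the hypersurface.

The arguments of \cite{DPS2} and \cite{O} use maximum principles on the whole manifold, and these break down when the curvature has no sign on a compact set. We use neither paper. Instead we consider, at each radius $r$, the slowest possible growth $\lambda(r)$ of a normalized plurisubharmonic function. A local operation makes such a function strictly plurisubharmonic on some ball without changing its growth. This gives many holomorphic functions of growth $e^{C\lambda(r)}$, while the minimality of $\lambda$ bounds their number. In the limit $r\to\infty$ we obtain a field of algebraic functions. We then control the image of $M$ by the Ohsawa--Takegoshi method and Morrey's inequality. This step replaces the Gauss--Bonnet estimates for which \cite{CZ} needs bounded curvature.

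Section 2 constructs the weights and proves the $L^2$ existence theorems. Section 3 contains the growth estimates and the Siegel theorem. The Main Theorem is proved in Section 4.

\section*{\S2. Plurisubharmonic weights and $L^2$ holomorphic sections}
\setcounter{section}{2}\setcounter{equation}{0}

Throughout, $M$ is as in the Main Theorem, $\omega$ is its K\"ahler form and $K$ its canonical bundle. We write psh for plurisubharmonic. Fix $o\in M$ and put $r(x)=d(o,x)$. Geodesic balls are closed, and $B(r)=B(o,r)$. Choose $r_0\ge1$ so that the bisectional curvature is positive on $\{r\ge r_0\}$, and set
$$r_1=r_0+4,\qquad r_2=r_0+6.$$

On $\{r>r_0\}$ the cotangent bundle is Griffiths negative. So $\log|S|^2$ is psh there if $S$ is a holomorphic section of $K^q$ with $q\ge0$, or a finite tuple of holomorphic $1$--forms.

Bishop--Gromov comparison in $B(x,r(x)-r_0)$ gives $Vol\,B(x,1)\ge c(1+r(x))^{-2n}$. The Ricci curvature is bounded below on all of $M$. Hence the mean value inequality and the Cheng--Yau gradient estimate give
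\begin{equation}\label{mv}
|S(x)|^2\le C(1+r(x))^{2n}\int_{B(x,1)}|S|^2,\qquad
|dg(x)|\le C\max_{B(x,1)}|g|.
\end{equation}
Here $S$ is a holomorphic function or $n$--form, and $g$ is a holomorphic function.

The first lemma localizes results of Wu \cite{W} and Liu \cite{L1}.

\st{Lemma 2.1} (a) Let $\gamma$ be a ray from $o$, and let $b(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$. Then $(b-r_1)^+$ is psh on $M$ and vanishes on $B(r_1)$.

(b) If $v$ is a continuous psh function on $M$, then $\max_{B(r)}v$ is a convex function of $\log(r-r_0)$ for $r>r_0$.

\st{Proof.} (a) We have $b\le r$. If $b(x)>r_0$, an asymptotic ray $\gamma_x$ from $x$ therefore stays in $\{r>r_0\}$. The function $b(x)+t-d(\gamma_x(t),\cdot)$ supports $b$ from below at $x$, and by comparison along $\gamma_x$ its complex Hessian at $x$ is at least $-C\omega/t$. So $b$ is psh on $\{b>r_0\}$.

(b) If not, then for some $A>0$ the function $v-A\log(r-r_0)$ has a local maximum at a point $y$ with $r(y)>r_0$. Take a minimal geodesic from $o$ to $y$ and keep its initial segment of length $r_0$ fixed. Move $y$ along a holomorphic disc $y(\tau)$ tangent to the complex radial direction. Vary the remaining segment with a field which is a linear function times a parallel field. By the second variation formula and the positivity of the holomorphic sectional curvature, its length $\ell(\tau)$ satisfies $\Delta_\tau\log\ell<0$ at $\tau=0$. But $v(y(\tau))-A\log\ell(\tau)$ has a local maximum at $0$. This contradicts the sub--mean--value property of $v(y(\tau))$. \eop

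For $L\ge r_2$, let ${\cal P}_L$ be the set of continuous psh functions $v\ge0$ on $M$ such that
$$v=0\ \hbox{ on }B(r_1),\qquad \max_{B(L)}v=1 .$$
It is nonempty by Lemma 2.1(a). The next proposition is the main use of strict positivity. The second variation computation in its proof is the one used for Busemann functions in \cite{W}.

\st{Proposition 2.2} For each $L\ge r_2$ there is a finite family of coordinate balls in $B(L)\setminus B(r_0+3)$ with the following property. For every $A>0$ and $v\in{\cal P}_L$ there are a ball $Q$ of the family and a smooth function $\varphi\ge0$ on $M$ such that
\begin{equation}\label{wt}
\varphi=0\ \hbox{ on }B(r_0+2),\qquad
\ddb\varphi\ge-Ric\ \hbox{ on }\{r\ge r_0\},\qquad
\ddb\varphi\ge A\omega\ \hbox{ on }Q,
\end{equation}
and $\max_{B(r)}\varphi\le C(L,A)\max_{B(r+1)}v+1$ for all $r$.

\st{Proof.} Replace $v$ by $16Lv$. Let $\Psi(d)=d^2/(1-d)$ and
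$$w(x)=\max_{d(x,y)<1}\big(v(y)-\Psi(d(x,y))\big).$$
Then $w$ is continuous, $v(x)\le w(x)\le\max_{B(x,1)}v$, and $w=0$ on $B(r_0+3)$.

Suppose $r(x)>r_0+1$. Let $y$ realize the maximum, put $d=d(x,y)$, and let $x(\tau)$ be a holomorphic disc centred at $x$. If $d=0$, the subharmonic function $v(x(\tau))$ supports $w(x(\tau))$ from below at $0$.

If $d>0$, let $\gamma$ be a minimal geodesic from $x$ to $y$. Let $W$ be the parallel field along $\gamma$ whose initial value is $\partial x/\partial({\rm Re}\,\tau)$. Choose a holomorphic disc $y(\tau)$ centred at $y$ with $\partial y/\partial({\rm Re}\,\tau)=W$ at $0$. Join $x(\tau)$ to $y(\tau)$ by a smooth family of curves with variation fields $W$ and $JW$, and let $\ell(\tau)$ be their length. The first variation vanishes. In the sum of the two second variations the boundary terms cancel, because holomorphic discs in a K\"ahler manifold are harmonic. Hence
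$$\Delta_\tau\ell(0)=-\int_\gamma\big(R(\dot\gamma,W,W,\dot\gamma)+R(\dot\gamma,JW,JW,\dot\gamma)\big)\le-c\,d\,|W|^2,$$
where $c>0$ is uniform for $x$ in a compact set. The function $v(y(\tau))-\Psi(\ell(\tau))$ supports $w(x(\tau))$ from below at $0$. Taking means over small circles, we conclude that $w$ is psh on $M$. We also conclude that $\ddb w\ge c_L\omega$, with $c_L>0$, on any open subset of $B(L)\setminus B(r_0+3)$ where the maximum is realized with $d\ge1/4$.

We now find such an open set. Put $a(x)=\max_{B(x,5/16)}v$. Walk along a minimal geodesic from $o$ towards a point of $B(L)$ where $v=16L$, and stop at distance $5/16$ from that point. This takes at most $16L$ steps of length at most $1/16$, and $a$ rises from $0$ to at least $16L$. So $a(x'')-a(x')\ge1$ for two consecutive points $x',x''$. For $x\in B(x',1/16)\subset B(L)$ it follows that
$$\max_{B(x,1/2)}v-\max_{B(x,1/4)}v\ge1 .$$
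As $\Psi(1/2)=1/2$, on this ball we have $d>1/4$, $w\ge1/2$ and $r>r_0+3$. We choose the finite family so that the interior of every ball of radius $1/16$ in $B(L)\setminus B(r_0+3)$ contains the closure of a member. Let $Q$ be a member inside $B(x',1/16)$.

Take $k\ge6$ with $kc_L\ge A+1$. Richberg's regularization \cite[Ch.~I, \S5]{D3}, which loses only an arbitrarily prescribed positive continuous multiple of $\omega$, gives a smooth $\psi$ with
$$kw\le\psi\le kw+1,\qquad \ddb\psi\ge-Ric\ \hbox{ on }\{r\ge r_0\},\qquad \ddb\psi\ge A\omega\ \hbox{ on }Q.$$
Put $\varphi=\chi(\psi)$, where $\chi$ is smooth and convex, $\chi(t)=0$ for $t\le1$, and $\chi(t)=t-2$ for $t\ge3$. \eop

The Ricci curvature may be negative on $B(r_0)$, so the equation $\db u=\beta$ need not be solvable. We show that the number of obstructions is bounded independently of the weight.

\st{Proposition 2.3} There are integers $N_p\le C(p+1)^n$, $p\ge0$, with the following property. Let $\varphi$ be a smooth function which vanishes on $B(r_0+2)$, and suppose that
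$$\Theta=(p+1)Ric+\ddb\varphi\ge0\quad\hbox{on }\{r\ge r_0\}.$$
Let ${\cal B}$ be a finite dimensional space of $\db$--closed $K^{-p}$--valued $L^2$ forms of type $(0,1)$ with compact support in $\{r>r_0+2,\ \Theta>0\}$. Then on a subspace of ${\cal B}$ of codimension at most $N_p$ there is a linear map $\beta\mapsto u$ such that
$$\db u=\beta,\qquad \int_M|u|^2e^{-\varphi}\le\int_M|\beta|^2_\Theta\,e^{-\varphi}.$$

\st{Proof.} All norms are taken with the weight $e^{-\varphi}$. For a smooth compactly supported $K^{-p}$--valued $(0,1)$--form $\alpha$, the Bochner--Kodaira formula reads
$$\|\db\alpha\|^2+\|\db^*\alpha\|^2=\|\overline\nabla\alpha\|^2+\int_M\Theta(\alpha,\alpha)e^{-\varphi}.$$
Let $Ric\ge-C_0\omega$ on $B(r_0)$, and $Ric\ge c_0\omega>0$ on the shell $Z=B(r_0+2)\setminus B(r_0)$. Let $\zeta$ be a cut--off function equal to $1$ on $B(r_0)$ and supported in a smooth domain $\Omega_0\subset B(r_0+2)$. Let $E$ be spanned by the forms $\zeta e$, where $e$ is a Dirichlet eigenform of $\overline\nabla^*\overline\nabla$ on $\Omega_0$ with eigenvalue at most $A(p+1)$.

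On $\Omega_0$ we have $\nabla^*\nabla\le2\overline\nabla^*\overline\nabla+C(p+1)$. Kato's inequality, applied to the heat trace at time $1/(p+1)$, gives $N_p:=\dim E\le C(p+1)^n$. If $\alpha\perp E$, then
$$A(p+1)\|\alpha\|^2_{B(r_0)}\le\|\overline\nabla(\zeta\alpha)\|^2\le2\|\overline\nabla\alpha\|^2+C_1\|\alpha\|^2_Z .$$
With $A=\max(2C_0,C_0C_1/c_0)$ we obtain
$$\|\db\alpha\|^2+\|\db^*\alpha\|^2\ge\int_{r>r_0+2}\Theta(\alpha,\alpha)e^{-\varphi}\qquad(\alpha\perp E).$$

By the Riesz theorem there are $u$ and $u'$, depending linearly on $\beta$, with $\|u\|^2+\|u'\|^2\le\int|\beta|_\Theta^2e^{-\varphi}$ and
$$\langle\beta,\alpha\rangle=\langle u,\db^*\alpha\rangle+\langle u',\db\alpha\rangle\qquad(\alpha\perp E).$$
The condition $\alpha\perp E$ has codimension $N_p$. So for $\beta$ in a subspace of codimension at most $N_p$, this identity holds for all test forms $\alpha$. By completeness it then holds on ${\rm Dom}\,\db\cap{\rm Dom}\,\db^*$.

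Given $\alpha\in{\rm Dom}\,\db^*$, apply the identity to the projection of $\alpha$ onto $\ker\db$. This projection changes neither $\langle\beta,\alpha\rangle$ nor $\db^*\alpha$. We get $\langle\beta,\alpha\rangle=\langle u,\db^*\alpha\rangle$, that is, $\db u=\beta$. \eop

\st{Corollary 2.4} Let $Q$ be a relatively compact coordinate ball outside $B(r_0+2)$ with centre $y$, and let $m,p\ge0$. There are constants $A$ and $C$ such that the following holds for every smooth $\varphi\ge0$ satisfying (\ref{wt}). The $m$--jets $a$ at $y$ in some subspace of codimension at most $N_p$ extend linearly to holomorphic sections $\sigma$ of $K^{-p}$ with
$$\int_M|\sigma|^2e^{-\varphi}\le C|a|^2 .$$

\st{Proof.} Regard $a$ as a polynomial in the coordinates $z$ of $Q$. Let $\vartheta$ be a cut--off function in $Q$, equal to $1$ near $y$. Apply Proposition 2.3 to the forms $\db(\vartheta a)$ with the weight
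$$\varphi+(n+m+1)\,\vartheta\log(|z|^2+\delta^2).$$
For large $A$ we have $\Theta\ge\omega$ on $Q$, uniformly in $\delta$. Let $\delta\to0$ along a sequence for which the subspaces converge and the solutions converge weakly. The limit $u$ vanishes to order greater than $m$ at $y$. Put $\sigma=\vartheta a-u$. \eop

We also need an Ohsawa--Takegoshi theorem, although $M$ is not known to be pseudoconvex. The usual proof applies, and we recall it. It rests on the following estimate \cite[\S3]{D2}. Let $\Phi$ be a smooth function on a complete K\"ahler manifold, and let $\eta,\mu$ be smooth bounded positive functions with
$$\Theta=\eta\,\ddb\Phi-\ddb\eta-\mu^{-1}\sqrt{-1}\,\partial\eta\wedge\db\eta\ge0.$$
Then every $\db$--closed $(n,1)$--form $\beta$ with compact support in $\{\Theta>0\}$ equals $\db u$ for some $u$ with
$$\int(\eta+\mu)^{-1}|u|^2e^{-\Phi}\le2\int|\beta|^2_\Theta e^{-\Phi}.$$

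\st{Lemma 2.5} Let $z:M\to\C^n$ be holomorphic and put $J=dz_1\wedge\cdots\wedge dz_n$. Let $\varphi$ be a smooth psh function on $M$. Suppose $z(x)=0$ and $J(x)\ne0$. Then there is a holomorphic $n$--form $S$ with $S(x)=J(x)$ which vanishes at all other points of $\{z=0,\ J\ne0\}$ and satisfies
$$\int_M|S|^2e^{-\varphi}(1+|z|^2)^{-n-2}\le C(n)\,e^{-\varphi(x)} .$$

\st{Proof.} Put $a=\log(|z|^2+\varepsilon^2)$, $b=\log(1+|z|^2)$ and $t=1+b-a$, with $0<\varepsilon<1$. Take
$$\eta=t+\log t,\qquad\mu=(1+t)^2,\qquad\Phi=\varphi+2b+n\log(|z|^2+\delta^2).$$
Then
$$\Theta=\eta\,\ddb\Phi+(1+t^{-1})\,\ddb(a-b)\ge\ddb a\ge\frac{\varepsilon^2\,\ddb|z|^2}{(|z|^2+\varepsilon^2)^2}.$$
Let $\vartheta$ be a cut--off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For small $\varepsilon$, let $S'=\vartheta(|z|/\varepsilon)J$ near $x$ and $S'=0$ elsewhere. Then $\int|\db S'|^2_\Theta e^{-\Phi}\le C(n)e^{-\varphi(x)}$, uniformly in $\delta$.

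Solve $\db u=\db S'$ and let $\delta\to0$. The limit $u$ is locally square integrable against $|z|^{-2n}$, so it vanishes on $\{z=0,\ J\ne0\}$. Since $\eta+\mu\le C(1+|z|^2)/|z|^2$, the form $S=S'-u$ has the required properties. \eop

\section*{\S3. Growth estimates and a Siegel theorem}
\setcounter{section}{3}\setcounter{equation}{0}

For $r\ge L\ge r_2$ define
$$\lambda_L(r)=\inf_{v\in{\cal P}_L}\max_{B(r)}v,\qquad\lambda=\lambda_{r_2}.$$
These functions are nondecreasing and at least $1$. By Lemma 2.1,
\begin{equation}\label{lam}
\lambda_L(r)\ge c_L\log r,\qquad\lambda(r)\le Cr .
\end{equation}
Let $S\ne0$ be a holomorphic section of $K^q$, $q\ge0$, and put $m_S(r)=\max_{B(r)}\log|S|$. If $c\ge m_S(r_1)$, the function $(\log|S|-c)^+$ is psh on all of $M$ and vanishes on $B(r_1)$. By the definition of $\lambda_L$,
\begin{equation}\label{bern}
\big(m_S(L)-c\big)\,\lambda_L(r)\le\big(m_S(r)-c\big)^+ .
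\end{equation}
The next proposition shows that holomorphic functions attain this least possible growth, up to a constant factor in the exponent.

\st{Proposition 3.1} Given $L\ge r_2$ and $m\ge0$, there is a constant $C$ with the following property. For every $r\ge L$ there are a ball $Q$ of the family in Proposition 2.2, and a subspace of codimension at most $N_0$ of the $m$--jets at its centre, whose elements $a$ extend linearly to holomorphic functions $g_a$ on $M$ with
$$\max_{B(r_1)}|g_a|\le C|a|,\qquad\max_{B(r)}|g_a|\le|a|\,e^{C\lambda_L(r+2)} .$$

\st{Proof.} Choose $v\in{\cal P}_L$ with $\max_{B(r+2)}v\le2\lambda_L(r+2)$. Apply Proposition 2.2, then Corollary 2.4 with $p=0$, and then (\ref{mv}). The first bound holds because $v\le1$ on $B(r_1+2)$. In the second, the factor $(1+r)^{2n}$ is absorbed by (\ref{lam}). \eop

We recall Siegel's counting argument.

\st{Lemma 3.2} Let ${\cal V}$ be a vector space of holomorphic sections of $K^q$, $q\ge0$. Suppose that $m_S(r_2)-m_S(r_1)\le d$ for all nonzero $S\in{\cal V}$. Then $\dim{\cal V}\le C(1+q+d)^n$.

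\st{Proof.} Cover $B(r_1)$ by finitely many coordinate balls whose doubles lie in $B(r_2)$. If $S$ vanishes to order $k$ at all their centres, the Schwarz lemma gives $m_S(r_1)\le m_S(r_2)+Cq-k\log2$. So ${\cal V}$ injects into the space of $k$--jets at these centres once $k\log 2>Cq+d$. \eop

\st{Lemma 3.3} For every $L\ge r_2$ we have $\lambda(r)\le C_L\lambda_L(r+2)$ for all large $r$.

\st{Proof.} Apply Proposition 3.1 with $m$ large. By Lemma 3.2 there is $g=g_a$ with $|a|=1$ and $m_g(r_2)-m_g(r_1)\ge1$. So (\ref{bern}) gives
$$\lambda(r)\le m_g(r)-m_g(r_1).$$
Since $Q\subset B(L)$, we have $m_g(L)\ge-C$, and hence $m_g(r)-m_g(L)\le C\lambda_L(r+2)$. When $\lambda_L(r)\ge2$, (\ref{bern}) also gives $m_g(L)-m_g(r_1)\le m_g(r)-m_g(L)$. These three inequalities prove the lemma. \eop

Since $\lambda(r)\le Cr$, there are radii $s_j\to\infty$ with $\lambda(s_j+4)\le2\lambda(s_j-2)$. Put $\Lambda_j=\lambda(s_j)$. By Lemma 3.3, for every $L$ we have $\lambda_L(s_j)\ge c_L\Lambda_j$ for large $j$. From now on, limits in $j$ are taken along a fixed free ultrafilter.

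Call a sequence $(S_j)$ of holomorphic sections of $K^q$, $q\ge0$, {\it admissible of degree $d$} if for some constant $C$
$$|S_j|\le C\ \hbox{ on }B(r_1),\qquad|S_j|\le Ce^{d\Lambda_j}\ \hbox{ on }B(s_j).$$
By (\ref{bern}) such a sequence is bounded on every compact set. So it has a locally uniform holomorphic limit on $M$. Let ${\cal A}(q,d)$ be the vector space of these limits, and put ${\cal A}(q)=\bigcup_d{\cal A}(q,d)$. Under multiplication both $q$ and $d$ add.

If the limit $S$ is nonzero, then $m_{S_j}(r_1)$ has a finite limit, and (\ref{bern}) gives $m_S(r_2)-m_S(r_1)\le d$. By Lemma 3.2,
\begin{equation}\label{dim}
\dim{\cal A}(q,d)\le C(1+q+d)^n .
\end{equation}
We shall often use the following consequence of (\ref{mv}) and (\ref{lam}).

\vskip 2mm
$(*)$ Let $\varphi_j\le C$ on $B(r_1+1)$ and $\varphi_j\le C\Lambda_j$ on $B(s_j+1)$. Let $S_j$ be holomorphic functions or $n$--forms with $\int|S_j|^2e^{-\varphi_j}\le C$. Then $(S_j)$ is admissible. Its degree and its bound on $B(r_1)$ depend only on $C$.
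\vskip 2mm

We now construct the map $G$. Apply Proposition 3.1 with $L=r_2$, $r=s_j+2$ and $m=(n+1)N_0+1$. Along the ultrafilter the ball $Q$ is constant; let $z$ be its coordinates. For each $i$, the subspace of jets contains a polynomial in $z_i$ alone, of norm one, of degree at most $N_0+1$ and without constant term. We obtain maps $G_j:M\to\C^n$ with admissible components. By (\ref{mv}),
$$|G_j|+|dG_j|\le e^{C\Lambda_j}\quad\hbox{on }B(s_j+1).$$
Write
$$G=(g_1,\dots,g_n)=\lim G_j,\qquad J=dg_1\wedge\cdots\wedge dg_n,$$
and let $J_j$ be the corresponding form of $G_j$. Then $J\in{\cal A}(1)$. The $m$--jet of $g_i$ is a nonconstant polynomial $p_i(z_i)$. So the coefficient of $J$ in $Q$ is $\prod p_i'(z_i)+O(|z|^m)$, and the product vanishes to order at most $nN_0<m$. Hence $J\not\equiv0$, and $g_1,\dots,g_n$ are algebraically independent.

\st{Proposition 3.4} The meromorphic functions $S/J$, $S\in{\cal A}(1)$, generate a finite extension ${\cal K}$ of $\C(g_1,\dots,g_n)$. One of them, $\theta$, is a primitive element. The field ${\cal K}$ contains ${\cal A}(0)$.

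\st{Proof.} Let $g_1,\dots,g_n\in{\cal A}(0,d_0)$, and let $f=S/J$. Suppose that $1,f,\dots,f^{e-1}$ are linearly independent over $\C(g)$. The sections $g^\alpha f^iJ^e$ with $|\alpha|\le k$ and $i<e$ are then linearly independent. They lie in ${\cal A}(e,kd_0+d_1)$, with $d_1$ independent of $k$. Letting $k\to\infty$ in (\ref{dim}) gives $e\le n!\,Cd_0^n$.

So the functions $S/J$ form a vector space of algebraic elements of bounded degree. By the primitive element theorem, one of maximal degree generates all the others. Finally, $g=gJ/J$ for $g\in{\cal A}(0)$. \eop

The next proposition compares the metric with this algebraic structure from both sides.

\st{Proposition 3.5} (a) If $x\ne x'$ are points of $\{J\ne0\}$ with $G(x)=G(x')$, then some $S\in{\cal A}(1)$ has $S(x)\ne0$ and $S(x')=0$.

(b) There are $S^1,\dots,S^N\in{\cal A}(1)$ such that
$$|dG|\le C(1+|G|)^{n+2}\sum_{a=1}^N|S^a/J|\qquad\hbox{on }\{J\ne0\}.$$

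(c) There is a holomorphic section $\sigma\not\equiv0$ of $K^{-n}$ such that $\sigma J^n\in{\cal A}(0)$ and, for some $k$,
$$\int_M|\sigma|^2(1+|G|^2)^{-k}<\infty .$$

\st{Proof.} (a) There are points $x_j'\to x'$ with $G_j(x_j')=G_j(x)$ and $J_j(x_j')\ne0$. Apply Lemma 2.5 with $z=G_j-G_j(x)$ and $\varphi=0$, and pass to the limit by $(*)$.

(b) Let $\chi$ be a smooth convex nondecreasing function with $\chi(t)\ge t$ and $\chi(t)=t$ for large $t$. Choose it constant up to a level exceeding all values of $\log|dG_j|^2$ on $B(r_1+1)$. Then $\varphi_j=\chi(\log|dG_j|^2)$ is smooth and psh on $M$.

Fix $x$ with $J(x)\ne0$. Lemma 2.5, followed by multiplication by a constant, gives holomorphic $n$--forms $S_j$ with
$$S_j(x)=\frac{e^{\varphi_j(x)/2}J_j(x)}{(1+|G_j(x)|)^{n+2}},\qquad
\int_M|S_j|^2e^{-\varphi_j}(1+|G_j|^2)^{-n-2}\le C(n).$$
By $(*)$, their limit lies in a bounded subset of a finite dimensional space ${\cal A}(1,d)$, and neither the subset nor $d$ depends on $x$. Take for $S^1,\dots,S^N$ a basis of this space.

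(c) By Lemma 2.1(b), $G$ is unbounded. Take $\chi$ smooth, convex and nondecreasing, of slope one for large $t$, and zero up to a level exceeding all values of $\log(1+|G_j|^2)$ on $B(r_1+1)$. Put
$$\varphi_j=k\,\chi\big(\log(1+|G_j|^2)\big).$$
Choose a small coordinate ball on whose closure $J\ne0$ and $|G|$ is large. For a large fixed $k$, the weights $\varphi_j$ satisfy (\ref{wt}) on this ball. Corollary 2.4, with $p=n$ and $m>N_n$, gives sections $\sigma_j$ with $m$--jets of norm one and $\int|\sigma_j|^2e^{-\varphi_j}\le C$. Their limit $\sigma$ is nonzero and satisfies the integral bound by Fatou's lemma. The functions $\sigma_jJ_j^n$ are admissible by $(*)$, applied with the weights $\varphi_j+n\log(1+|J_j|^2)$. \eop

\section*{\S4. Proof of the Main Theorem}
\setcounter{section}{4}\setcounter{equation}{0}

\st{Proof of (i).} Let $\Gamma^2(K^{-p})$ be the space of square integrable holomorphic sections of $K^{-p}$. If $s$ belongs to it, then by (\ref{mv}) the sequence $(sJ_j^p)$ is admissible of degree $C(p+1)$. So $s\mapsto sJ^p$ embeds $\Gamma^2(K^{-p})$ in ${\cal A}(0,C(p+1))$, and (\ref{dim}) gives
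$$\dim\Gamma^2(K^{-p})\le C(p+1)^n .$$

Let $\Omega$ be a relatively compact smooth domain in $\{r>r_0+2\}$, with $Ric\ge c\,\omega$ on $\Omega$, $c>0$. We use Demailly's asymptotics for the Dirichlet spectrum \cite{D1}. They give, for each $\varepsilon>0$, a space of $W_0^{1,2}$ sections $s$ of $K^{-p}$ over $\Omega$ on which $\|\db s\|^2\le\varepsilon p\|s\|^2$, of dimension at least
$$\frac{p^n}{n!}\int_\Omega\Big(\frac{Ric}{2\pi}\Big)^n-o(p^n).$$
Take $\varepsilon=c/2$ and apply Proposition 2.3 with $\varphi=0$. On a subspace of codimension at most $N_p$ we solve $\db u=\db s$ with $\|u\|^2\le\frac12\|s\|^2$. Then $s\mapsto s-u$ is an injection into $\Gamma^2(K^{-p})$. Since $N_p\le C(p+1)^n$, letting $p\to\infty$ bounds $\int_\Omega Ric^n$ independently of $\Omega$. \eop

\st{Proof of (ii).} Let $F(z,t)$ be the irreducible polynomial with $F(G,\theta)=0$, and put $f=\sigma J^n\in{\cal K}$. Each of the functions $S^a/J$, $f$ and $1/f$ is a polynomial in $\theta$ with coefficients in $\C(g)$. Let $P(z)$ be the product of the denominators of all these coefficients, the leading coefficient of $F$ in $t$, and the discriminant of $F$. Then
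$$Y=\{(z,t)\in\C^{n+1}:\ F(z,t)=0,\ P(z)\ne0\}$$
is a connected smooth affine variety and a finite unramified covering of $\{P\ne0\}$. The functions just listed are regular on $Y$. Put $U=\{P\circ G\ne0\}$ and $\pi=(G,\theta)$. We show that $\pi$ maps $U$ biholomorphically onto $Y$.

On $U\cap\{J\ne0\}$ the map $\pi$ takes values in $Y$. As $Y\to\{P\ne0\}$ is proper, $1/f$ is bounded near each point of $U$. Since $f=\sigma J^n$, the form $J$ has no zeros on $U$. So $\pi:U\to Y$ is a local biholomorphism.

Suppose $\pi(x)=\pi(x')$. Each function $S/J$ with $S\in{\cal A}(1)$ is the pullback of a rational function on $Y$. It therefore takes the same value at $x$ and $x'$, and $x=x'$ by Proposition 3.5(a). We may thus regard $U$ as an open subset of $Y$.

Suppose that $U$ has a boundary point in $Y$, and let $Q$ be a small Euclidean ball around it in the coordinates $z$. By completeness, $r\to\infty$ at every point of $Q\cap\partial U$: a sequence with $r$ bounded has a limit point in $M$, and $P\circ G\ne0$ there.

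By Proposition 3.5(b), $|dG|$ is bounded on $Q\cap U$. Hence the Euclidean gradient of the $1$--Lipschitz function $r$ satisfies
\begin{equation}\label{grad}
|\nabla_zr|\le C\,|dG|^{n-1}/|J|\le C/|J| .
\end{equation}
Lebesgue measure $dm(z)$ is a constant multiple of $|J|^2\omega^n$, and $|f|$ is bounded below on $Q$. So Proposition 3.5(c) gives
$$\int_{Q\cap U}|J|^{-2n-2}\,dm(z)\le C\int_{Q\cap U}|\sigma|^2\,\omega^n<\infty .$$
Extend $\min(r,k)$ by the constant $k$ to $Q\setminus U$. The resulting functions are locally Lipschitz on $Q$, and their gradients are bounded in $L^{2n+2}(Q)$ independently of $k$. Since $2n+2$ exceeds the real dimension, Morrey's inequality bounds their oscillation independently of $k$. This is absurd for large $k$. Hence $U=Y$.

Finally, $\pi_1(Y)$ is finitely generated, and it surjects onto $\pi_1(M)$. \eop

For the rest of the paper $n=2$. The set $V=M\setminus U$ is a closed analytic curve, which so far may have infinitely many components.

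Let $X$ be a smooth projective compactification of $Y$ with simple normal crossing boundary. Then $\pi$ extends to a meromorphic map from $M$ to $X$. Call $x\in M$ {\it regular} if $\pi$ is a local biholomorphism at $x$. Since $U$ is dense, $\pi$ is injective on the regular points. Let $O\supset Y$ be their image, an open subset of $X$.

A finite holomorphic map of degree one between smooth germs is biholomorphic. So a point $x$ which is not regular is one of the discrete set of indeterminacy points, or lies on a component of $V$ which $\pi$ contracts to a point. Let $C_x$ be the set of limit values of $\pi|_U$ at such an $x$. It is a compact connected curve if $x$ is an indeterminacy point, and a single point otherwise. It is disjoint from $O$, because $\pi^{-1}$ is continuous on $O$.

\st{Lemma 4.1} If a component $E'$ of $X\setminus Y$ meets $O$, then $E'\setminus O$ is countable.

\st{Proof.} The sets $C_x$ meet $E'$ in countably many points altogether. Only finitely many of these come from points $x\in B(r_0)$. Remove them from $E'$, together with finitely many other points, to get a connected curve $E''$ which meets no other boundary component. We may assume that two rational functions $z_1,z_2$ give local coordinates at every point of $E''$, with $E''=\{z_1=0\}$ locally. Using the metric of $M$, define on $O$ near $E''$
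$$u_1=\log\big(|dz_1|^2+|dz_2|^2\big),\qquad u_2=\log|dz_1\wedge dz_2|^2 .$$
By Proposition 3.5(b), for a large integer $l$ the functions $u_i+l\log|z_1|^2$ are locally bounded above near $E''$.

Near a point of $E''\cap O$ the $u_i$ are smooth. A point of $E''\setminus O$ has a neighbourhood which misses $\pi(U\cap B(r_0))$. There $u_i+l\log|z_1|^2$ is psh off $E''$, and so extends as a psh function. Thus $u_i+l\log|z_1|^2$ is quasi--psh near all of $E''$.

By Siu's theorem \cite{Si}, its Lelong number along the connected curve $E''$ equals its minimum outside a countable set. Looking at $E''\cap O$, we see that this minimum is the Lelong number of $l\log|z_1|^2$. By Siu's decomposition, $u_i$ itself is therefore quasi--psh, and its Lelong number is zero outside a countable subset of $E''$.

Let $y\in E''$ lie outside this subset. Near $y$ the function $u_1$ is bounded above, and $e^{-3u_2}$ is integrable by Skoda's theorem \cite{Sk}. As in (\ref{grad}),
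$$|\nabla_zr|\le Ce^{(u_1-u_2)/2}\in L^6$$
off $E''$. Since $E''$ has real codimension two, $r$ is of class $W^{1,6}$ near $y$, and hence bounded near $y$. So $y$ is a limit value of $\pi$ at some point of $M$. Then either $y\in O$, or $y$ is one of the countably many points of $E'$ lying in some $C_x$. \eop

The finiteness argument for harmonic forms in the next proof follows Gromov and Lawson \cite{GL}.

\st{Lemma 4.2} The curve $V$ has finitely many irreducible components.

\st{Proof.} We first show that the intersection form on $H_2(M,\R)$ has finite rank. Outside $B(r_0)$ the curvature term of the Weitzenb\"ock formula for $2$--forms is nonnegative. Indeed, on a real $(1,1)$--form with eigenvalues $\mu_1,\mu_2$ it is a positive multiple of $R_{1\bar12\bar2}(\mu_1-\mu_2)^2$, and on $(2,0)$--forms it is a positive multiple of the scalar curvature. Integration by parts with cut--off functions gives
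$$\int_M|\nabla\xi|^2\le C\int_{B(r_0)}|\xi|^2$$
for every $L^2$ harmonic $2$--form $\xi$. By Rellich's lemma these forms make up a finite dimensional space. For closed compactly supported $2$--forms $\alpha$ and $\beta$, the integral $\int\alpha\wedge\beta$ is unchanged when $\alpha$ is replaced by its harmonic projection. So the rank is finite.

Now let $E_1,\dots,E_m$ be components of $V$. If $\pi$ contracts $E_i$ to a point, this point lies in $X\setminus Y$, and we blow it up. This lowers the order of vanishing along $E_i$ of the Jacobian of $\pi$. So after finitely many steps none of $E_1,\dots,E_m$ is contracted. Each $E_i$ then maps into a boundary component $E_i'$ which meets $O$. By Lemma 4.1, $E_i'\cap O$ is connected, so it corresponds to a single component of $V$. Hence the $E_i'$ are distinct.

Let $D$ be the union of the boundary components disjoint from $O$. By Lemma 4.1,
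\begin{equation}\label{OT}
O=X\setminus(D\cup T),
\end{equation}
where $T$ is a countable closed subset of $X\setminus D$. By general position, $2$--cycles in $X\setminus D$ can be moved off $T$. So the image of $H_2(O,\R)$ in $H_2(X,\R)$ is the orthogonal complement of the components of $D$.

The difference between $b_2(X)$ and the number of boundary components does not change under our blow--ups. So this complement has dimension at least $m-C$, with $C$ independent of $m$. Its radical is an isotropic space of divisor classes, which has dimension at most one by the Hodge index theorem. Since $O$ embeds in $M$, the intersection form of $M$ has rank at least $m-C-1$. Thus $m$ is bounded. \eop

\st{Proof of (iii).} By Lemma 4.2 and its proof, we may choose $X$ so that no component of $V$ is contracted. Then $O$ is identified with $M\setminus I$, where $I$ is the discrete set of indeterminacy points, and (\ref{OT}) holds.

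Every end of $M$ contains the tail of a ray from $o$. By Lemma 2.1(a), it carries a psh function which tends to $+\infty$ along that ray. A psh function on a punctured neighbourhood of a point in a normal surface is bounded above near the point. Therefore:

\vskip 2mm
$(**)$ No end of $M$ is a punctured neighbourhood of a point in a normal surface.
\vskip 2mm

Suppose $T\ne\emptyset$. By Baire's theorem $T$ has an isolated point $y$. It lies on none of the curves $C_x$, since these miss $O$. Hence $r\to\infty$ at $y$, which contradicts $(**)$. So $M\setminus I=X\setminus D$.

A punctured ball around a point of $I$ is an end of $X\setminus D$. These ends correspond to the connected components of $D$, so $I$ is finite. Replace each component which arises in this way by the corresponding point of $I$. We get a smooth compact surface with two algebraically independent meromorphic functions, and it is projective by the Chow--Kodaira theorem. Changing notation, we now have $M=X\setminus D$, with $X$ smooth and projective and $D$ a curve.

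The functions $g_1,g_2$ are rational on $X$, regular on $M$ and algebraically independent. So the divisor $D$ is big. The positive part $H$ of its Zariski decomposition is an effective nef ${\bf Q}$--divisor supported on $D$ with $H^2>0$. Some connected component of $D$ therefore supports a divisor of positive square. By the Hodge index theorem, any other connected component is negative definite. By Grauert's criterion it could be contracted to a normal point, contrary to $(**)$. Hence $D$ is connected.

We have $H\cdot D_i\ge0$ for all irreducible components $D_i$ of $D$, with strict inequality for at least one. If $H\cdot D_i>0$, adding a small positive multiple of $D_i$ to $H$ preserves this inequality. It also makes $H$ positive on every component which meets $D_i$, and leaves its degree on the others unchanged. Since $D$ is connected, repeating this step and clearing denominators gives an effective divisor with support $D$ and ample normal bundle.

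By \cite[Ch.~III, Theorem 4.2]{Ha}, a large multiple of such a divisor has no base points and defines a birational morphism which is an isomorphism near $D$. For a sufficiently large multiple the image is normal. The image of $D$ is a hyperplane section, and $D$ is its full preimage. So the morphism maps $M$ properly onto a normal affine surface, and it is an isomorphism outside finitely many points of that surface. This proves (iii), and with it the Main Theorem. \eop

\begin{thebibliography}{DPS2}

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, Positively curved complete noncompact K\"ahler manifolds, Acta Math. Sci. 29B (2009), 829--845; arXiv:math/0211373.

\bibitem[DPS1]{DPS1} V. Datar, V. P. Pingali and H. Seshadri, Uniformisation of complete K\"ahler surfaces with positive sectional curvature, arXiv:2604.11220.

\bibitem[DPS2]{DPS2} V. Datar, V. P. Pingali and H. Seshadri, Positive bisectional curvature, Ricci mass, and the fundamental group, arXiv:2610.09989.

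\bibitem[D1]{D1} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$--cohomologie, Ann. Inst. Fourier 35 (1985), 189--229.

\bibitem[D2]{D2} J.-P. Demailly, On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem, Progr. Math. 188, Birkh\"auser, 2000, 47--82.

\bibitem[D3]{D3} J.-P. Demailly, Complex Analytic and Differential Geometry, Institut Fourier, 2012.

\bibitem[GW]{GW} R. E. Greene and H. Wu, $C^\infty$ convex functions and manifolds of positive curvature, Acta Math. 137 (1976), 209--245.

\bibitem[GL]{GL} M. Gromov and H. B. Lawson, Positive scalar curvature and the Dirac operator on complete Riemannian manifolds, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem[Ha]{Ha} R. Hartshorne, Ample Subvarieties of Algebraic Varieties, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Hu]{Hu} A. Huber, On subharmonic functions and differential geometry in the large, Comment. Math. Helv. 32 (1957), 13--72.

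\bibitem[L1]{L1} G. Liu, Three--circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds, Duke Math. J. 165 (2016), 2899--2919.

\bibitem[L2]{L2} G. Liu, On Yau's uniformization conjecture, Cambridge J. Math. 7 (2019), 33--70.

\bibitem[Mo]{Mo} N. Mok, An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties, Bull. Soc. Math. France 112 (1984), 197--258.

\bibitem[O]{O} OpenAI, Uniformization of complete K\"ahler manifolds with positive bisectional curvature, preprint, September 2026, github.com/openai/math.

\bibitem[R]{R} C. P. Ramanujam, A topological characterisation of the affine plane as an algebraic variety, Ann. of Math. 94 (1971), 69--88.

\bibitem[Si]{Si} Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, Invent. Math. 27 (1974), 53--156.

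\bibitem[SY]{SY} Y.-T. Siu and S.-T. Yau, Compactification of negatively curved complete K\"ahler manifolds of finite volume, Ann. of Math. Studies 102 (1982), 363--380.

\bibitem[Sk]{Sk} H. Skoda, Sous--ensembles analytiques d'ordre fini ou infini dans $\C^n$, Bull. Soc. Math. France 100 (1972), 353--408.

\bibitem[W]{W} H. Wu, An elementary method in the study of nonnegative curvature, Acta Math. 142 (1979), 57--78.

\bibitem[WZ]{WZ} H. Wu and F. Zheng, Examples of positively curved complete K\"ahler manifolds, in Geometry and Analysis No.~1, Adv. Lect. Math. 17, International Press, 2011, 517--542.

\end{thebibliography}
\end{document}
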